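\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{remarks}[lemma]{Remarks}
\newtheorem{example}[lemma]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\pp}{\mathbb P}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\D}{\mathcal D}
\newcommand{\Err}{\mathcal E}
\newcommand{\tloc}{\tau_{\mathrm{loc}}}

\title{The third term for bootstrap percolation\\ via adiabatic growth of droplets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider \emph{two-neighbour bootstrap percolation} on $\Z^2$ with initial density $p\to0$, and determine the logarithm of the infection time $\tau$ of the origin up to a polylogarithmic error. With probability tending to one,
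\[
\log\tau=\frac{\pi^2}{18p}-\frac{\lambda_2}{p^{1/2}}+\frac{\lambda_3}{p^{1/4}}+O\big(\log^C(1/p)\big),
\]
where $\lambda_2\approx3.527$ and $\lambda_3\approx1.376$ are explicit integrals. The third term is new, including its order of magnitude, and $\lambda_2$ is half the previously stated value. We deduce the critical probability of the $n\times n$ grid up to an error $(\log\log n)^C/(\log n)^2$, and obtain the analogous expansion of $\log\tau$ for the Frob\"ose model. The proof treats the growth of a droplet as a non-unitary \emph{adiabatic evolution}. The growth probabilities form the inverse of an explicit difference operator with slowly varying coefficients, and the three terms are integrals of spectral data of its exponential deformations.
\end{abstract}

\section{Introduction}

This paper is concerned with the fine asymptotics of the metastability threshold of planar bootstrap percolation, which we approach as an adiabatic problem. We begin with the model and what is known about it.

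In two-neighbour bootstrap percolation \cite{CLR}, the sites of $\Z^2$ are initially infected independently with probability $p$. At each time step, every site with at least two infected neighbours becomes infected, and stays so. For small $p$, the origin is infected at a very large time $\tau$ by a rare droplet coming from far away. Aizenman and Lebowitz \cite{AL} showed that $\log\tau$ is of order $1/p$, and Holroyd \cite{Hol} that $p\log\tau\to\pi^2/18$. This limit is far from the values seen in simulations, which prompted a long study of the corrections. The work of Gravner and Holroyd \cite{GH08,GH09}, Gravner, Holroyd and Morris \cite{GHM}, and Hartarsky and Morris \cite{HM} shows that the second term is negative and of order $p^{-1/2}$. That it has a limiting constant is Conjecture~7.1 of \cite{HM}.

The sharpest results to date are due to Hartarsky and Teixeira \cite{HT}. They proved a \emph{locality} theorem: $\log\tau$ changes by at most a power of $\log(1/p)$ if droplets are only allowed to grow by absorbing single sites. For a simpler variant, the Frob\"ose model \cite{Fro}, they then found the second constant, with an error $p^{-1/3}\log^2(1/p)$ which they did not expect to be the order of the next term. They also state a two-term expansion with the same error for the two-neighbour model, of which only the upper bound is proved in detail. The rest of the expansion, from $p^{-1/3}$ down to the polylogarithmic scale, was left open for both models.

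We show that this range contains exactly one more term, which is positive and of order $p^{-1/4}$, and we compute it (Theorem~\ref{thm:main}). For the critical probability of the $n\times n$ grid, this gives an expansion whose error exceeds the width of the critical window \cite{GH08} by only a power of $\log\log n$ (Corollary~\ref{cor:pc}). For the Frob\"ose model our second constant agrees with that of \cite{HT}. For the two-neighbour model it is half of the value stated there; see Remarks~\ref{rem:HT}.

Our strategy comes from the work of Hanson, Joye, Pautrat and Raqu\'epas \cite{HJPR} on repeated interaction systems. They write exponential moments as long products of slowly varying, exponentially deformed positive maps. Such a product follows the instantaneous Perron--Frobenius eigenvector, so its logarithm is essentially the integral of the logarithm of the instantaneous eigenvalue. In our problem, time is the size of the droplet, the adiabatic parameter is $1/p$, and the state is the difference between width and height. The instantaneous eigenvector is a Gaussian, and the term $p^{-1/4}$ is the integrated zero-point energy of the corresponding harmonic oscillator.

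The adiabatic theorem of \cite{HJPR} assumes a fixed spectral gap, whereas the gap of this oscillator closes as $p\to0$. We therefore prove the adiabatic statement we need by comparison. The growth probabilities form the inverse of an explicit difference operator of finite range. Its coefficients have both signs, but its inverse is non-negative, so perturbations of the adiabatic approximation can serve as sub- and supersolutions. This replaces the table of 221 transitions needed in \cite{HT} by a single formula, \eqref{eq:symbol} below. The function $g$ in the first term is Holroyd's, the number $2+\sqrt2$ in the second was discovered in \cite{HT}, and our lower bound on $\tau$ uses the locality theorem of \cite{HT}. Slowly varying transfer matrices were applied to a related one-dimensional problem in \cite{KR}, and explicit sub- and supersolutions to bivariate recurrences in \cite{EFW}.

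\smallskip
The paper is organized as follows. Section~\ref{sec:frame} introduces the models, droplets and constants. Section~\ref{sec:prop} gives the exact equation for the growth probabilities and states our adiabatic result. Section~\ref{sec:one} treats a single droplet, and Section~\ref{sec:gen} the infection time and the critical probability. The instantaneous spectral data are computed in Appendix~\ref{app:data}, and the adiabatic result is proved in Appendix~\ref{app:adiab}.

\section{General framework}\label{sec:frame}

Throughout, $p$ is sufficiently small, and
\[
q=-\log(1-p),\qquad \Lambda=\log(1/p),\qquad K=\Lambda^3,\qquad \mu=2+\sqrt2,\qquad \bar\mu=2-\sqrt2 .
\]
We write $X\lesssim Y$ or $X=O(Y)$ if $|X|\le CY$ for an absolute constant $C$. We write $X\gtrsim Y$ if $X\geq Y/C$, and $X\asymp Y$ if both hold. The symbol $o(\cdot)$ refers to $p\to0$, uniformly in all other variables.

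A \emph{rectangle} is a product of two non-empty intervals of $\Z$, finite unless stated otherwise. If its width is $a$ and its height is $b$, we set
\[
m=\tfrac12(a+b),\qquad \delta=\tfrac12(a-b),
\]
and call $m$ its \emph{size}. Functions of $(a,b)$ are also viewed as functions of rectangles. Distances are $\ell^1$ distances.

\subsection{Bootstrap percolation and locality}

Let $A\subset\Z^2$, the set of initially infected sites, contain each site independently with probability $p$. We treat two update rules together, distinguished by a parameter $\nu$.
\begin{description}
\item[Two-neighbour ($\nu=2$)] A site becomes infected if two of its neighbours are infected.
\item[Frob\"ose ($\nu=1$)] A site becomes infected if it is a corner of a unit square whose other three corners are infected.
\end{description}
In both cases, $\tau$ is the first time at which the origin is infected.

In the \emph{local} dynamics \cite{GH09,HT}, one site $x\in A$ is initially a germ. At each step, the update rule is applied only when one of the infected neighbours it uses is a germ, and then the infected neighbours of the current germs become germs. Let $\tloc$ be the infimum over $x\in A$ of the resulting infection time of the origin. We quote the following result.

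\begin{theorem}[{\cite[Theorem 1.1]{HT}}]\label{thm:loc}
There is an absolute constant $C_0$ such that, for both models,
$\pp\big(1\le \tloc/\tau\le\exp(\Lambda^{C_0})\big)\to1$ as $p\to0$.
\end{theorem}

\subsection{Droplets}\label{sec:drop}

For a possibly unbounded rectangle $R$, let $\partial R=\{x: 1\le\operatorname{dist}(x,R)\le\nu\}$. Let $B$ be a rectangle or $\Z^2$. We call $R\subset B$ \emph{closed in $B$} if $A\cap B\cap\partial R=\emptyset$. A non-empty intersection of closed rectangles is closed, which allows the following definition.

\begin{definition}
The \emph{droplet} $\Delta_B(R)$ is the smallest, possibly unbounded, rectangle that contains $R$ and is closed in $B$. We write $\Delta(x)=\Delta_{\Z^2}(\{x\})$, and set
\[
G(R,R')=\pp\big(\Delta_{R'}(R)=R'\big)\quad(R\subset R'),\qquad
\Pi(m)=\pp\big(\Delta(0)\text{ has size at least }m\big).
\]
In particular, $\Pi(\infty)$ is the probability that $\Delta(0)$ is unbounded.
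\end{definition}

Droplets can be built by \emph{absorption}. As long as the current rectangle $R'$ is not closed in $B$, pick a site of $A\cap B\cap\partial R'$ and pass to the smallest rectangle containing it and $R'$. Each step increases the size by $\frac12$ or $1$. Every rectangle $R'$ reached from $R$ lies in $\Delta_B(R)$ and satisfies $\Delta_{R'}(R)=R'$. Whatever the choices, the procedure can therefore only stop at $\Delta_B(R)$. For both update rules, an infected rectangle and an absorbed site together infect the next rectangle. Finally, the event defining $G(R,R')$ is increasing in $A$ and depends only on $A\cap R'$.

\subsection{The constants}

For $z>0$ and $s\in\mathbb R$, put $f=1-\e^{-z}$ and
\begin{equation}\label{eq:kw}
k(z,s)=1-f\e^{s}-(\nu-1)\e^{-z}f\e^{2s},\qquad
w(z,s)=(\nu-1)\e^{-z}\e^{s}(1-f\e^{s}).
\end{equation}
Let $g(z)$ be the unique real zero of $k(z,\cdot)$. Thus $\e^{-g}=f$ if $\nu=1$, and $\e^{-g}=\frac12\big(f+\sqrt{f(4-3f)}\big)$ if $\nu=2$. Define
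\[
\kappa(z)=-\partial_sk(z,g(z)),\qquad w_*(z)=\frac{w(z,g(z))}{\kappa(z)},\qquad h=\sqrt{\mu\,(w_*^2-g')},
\]
and
\begin{equation}\label{eq:lambdas}
\lambda_1=\int_0^\infty g,\qquad \lambda_2=\int_0^\infty h,\qquad \lambda_3=\int_0^\infty\sqrt{\frac{g''}{8h}},\qquad
\Psi=\frac{\lambda_1}{p}-\frac{\lambda_2}{p^{1/2}}+\frac{\lambda_3}{p^{1/4}} .
\end{equation}
The value of $\lambda_1$ is computed in \cite{Hol}, and the other two integrals are rewritten in Appendix~\ref{app:data}. For the two-neighbour model, $\lambda_1=\pi^2/18$ and
\begin{equation}\label{eq:values2}
\begin{aligned}
\lambda_2&=\sqrt\mu\int_0^1\frac{\sqrt{3-y}}{1-y+y^2}\dd y\approx3.5273,\\
\lambda_3&=\frac1{\sqrt8\,\mu^{1/4}}\int_0^1\sqrt{\frac{4-y+y^2}{y(1-y)(1-y+y^2)}}\,\frac{\mathrm dy}{(3-y)^{1/4}}\approx1.376 .
\end{aligned}
\end{equation}
For the Frob\"ose model,
\begin{equation}\label{eq:values1}
\lambda_1=\frac{\pi^2}6,\qquad\lambda_2=\pi\sqrt\mu,\qquad \lambda_3=\frac{\Gamma(1/4)^2}{\sqrt{8\pi}\,\mu^{1/4}}\approx1.929 .
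\end{equation}

\section{Properties of the growth probabilities}\label{sec:prop}

We first derive an exact linear equation for $G$. We then use it to invert $G$, and describe approximate solutions for the inverse operator.

\subsection{A balance equation}

For $R'\subset R''$, let $E(R',R'')=(1-p)^{|R''\cap\partial R'|}$ be the probability that $R'$ is closed in $R''$.

\begin{lemma}\label{lem:balance}
For all rectangles $R\subset R''$,
\[
\sum_{R\subset R'\subset R''}G(R,R')\,E(R',R'')=1 .
\]
\end{lemma}

\begin{proof}
Absorption in $R''$ stops at $R'$ if and only if absorption in $R'$ reaches $R'$ and $R'$ is closed in $R''$. These two events depend on disjoint sets of sites. The summand is therefore $\pp(\Delta_{R''}(R)=R')$.
\end{proof}

\subsection{The inverse operator and its deformations}

Given integers $a,b\ge1$ and real $s,t$, write
\[
k_1=k(qb,s),\quad w_1=w(qb,s),\quad k_2=k(qa,t),\quad w_2=w(qa,t),\quad W=p\,w_1w_2,
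\]
and
\begin{equation}\label{eq:symbol}
\D_{a,b}(s,t)=k_1^2k_2^2-4Wk_1k_2+2W^2+2pW(w_1k_2+w_2k_1)-(4p-p^2)W^2 .
\end{equation}
This has the form $\sum_{0\le i,j\le4}d_{ij}(a,b)\,\e^{is+jt}$ with $d_{ij}=O(1)$. We define a difference operator by
\[
D\varphi(a,b)=\sum_{0\le i,j\le4}d_{ij}(a,b)\,\varphi(a+i,b+j).
\]
In other words, $\D_{a,b}(s,t)$ is the result of applying the deformed operator $\e^{-as-bt}D\,\e^{as+bt}$ to the constant function $1$. Note that $D\varphi$ at size $m$ only involves values of $\varphi$ at sizes in $[m,m+4]$.

\begin{proposition}\label{prop:inverse}
For every finitely supported function $\varphi$ of $(a,b)$ and every rectangle $R$,
\begin{equation}\label{eq:inverse}
\varphi(R)=\sum_{R'\supset R}G(R,R')\,D\varphi(R').
\end{equation}
\end{proposition}

\begin{proof}
For $n\in\Z_{\ge0}^4$, let $R+n$ be obtained by moving the right, top, left and bottom sides of $R$ outwards by $n_1,n_2,n_3,n_4$. Set $\nabla\varphi(R)=\sum_{n\in\{0,1\}^4}(-1)^{|n|}\varphi(R+n)$. Telescoping and Lemma~\ref{lem:balance} give
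\[
\varphi(R)=\sum_{R''\supset R}\nabla\varphi(R'')=\sum_{R'\supset R}G(R,R')\sum_{R''\supset R'}E(R',R'')\nabla\varphi(R''),
\]
where all sums are finite. The inner sum equals $\sum_nc_n\varphi(R'+n)$, where, as formal power series,
\begin{equation}\label{eq:gf}
\sum_nc_nT^n=\prod_{j=1}^4(1-T_j)\sum_nE(R',R'+n)\,T^n .
\end{equation}
Let $R'$ have dimensions $(a,b)$. Put $u_1=u_3=\e^{-qb}$ and $u_2=u_4=\e^{-qa}$. With indices modulo $4$,
\[
E(R',R'+n)=\prod_{j=1}^4u_j^{\min(n_j,\nu)}\ \prod_{j=1}^4\big(1-p\,\mathbf 1_{\{n_jn_{j+1}\ne0\}}\big)^{\nu-1}.
\]
The second product accounts for the four corner sites of $\partial R'$ when $\nu=2$. For $u=\e^{-z}$, the series $(1-T)\sum_{n\ge0}u^{\min(n,\nu)}T^n$ is a polynomial, equal to $k(z,s)$ at $T=\e^s$. If $\nu=2$, the same series restricted to $n\ge1$ gives $w(z,s)$.

For $\nu=1$, substituting $T_1=T_3=\e^s$ and $T_2=T_4=\e^t$ in \eqref{eq:gf} thus gives $k_1^2k_2^2$. For $\nu=2$, expand the second product as a sum over sets of corners. A set of $j$ corners has weight $(-p)^j$. Each side that touches it contributes a factor $w$, and each other side a factor $k$. The non-empty sets are four single corners, two opposite pairs, four adjacent pairs, four triples and the full set. Together with the empty set, they give \eqref{eq:symbol}.
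\end{proof}

Since $G\ge0$, information on the sign of $D\varphi$ yields bounds on $G$.

\subsection{An adiabatic result}

For real $m>0$, define
\[
\gamma(m)=g(qm),\qquad \chi(m)=\sqrt q\,h(qm),\qquad \omega=\sqrt{2\chi\gamma''},\qquad
\Phi(m)=2\int_0^m\Big(\gamma-\chi+\frac{\omega}{4\chi}\Big),
\]
where primes on $\gamma$ and $\omega$ denote derivatives in $m$. We also need
\[
\ell(m)=\frac{1-\e^{-qm}}q,\qquad N(m)=\ell(m)\,\e^{-\nu qm}.
\]
Here $\ell$ is the scale on which the coefficients of $D$ vary, and $N$ acts as a local adiabatic parameter. Our test functions are
\begin{equation}\label{eq:test}
\varphi^{\pm}_\theta(a,b)=\exp\Big(\Phi(m)-\big(\gamma'(m)+\theta\omega(m)\big)\delta^2\mp2K\int_1^m\frac1\ell\Big),\qquad\theta\in\{\tfrac12,1\}.
\end{equation}

\begin{remark}
The choice \eqref{eq:test} is motivated as follows. The leading term $k_1^2k_2^2$ of \eqref{eq:symbol} vanishes at the deformation $(s,t)=(\gamma(b),\gamma(a))$. The corner terms and the variation of the coefficients shift the relevant zero by $-\chi$. What remains in the variable $\delta$ is a harmonic oscillator with ground state $\e^{-\omega\delta^2}$, whose zero-point energy shifts the zero by a further $\omega/(4\chi)$. Thus, for $\theta=1$ and without its last term, \eqref{eq:test} is the instantaneous eigenvector multiplied by the accumulated instantaneous eigenvalue, as in \cite{HJPR}. The last term is there to dominate all errors.
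\end{remark}

The size of these functions is given by the following lemma, proved in Appendix~\ref{app:data}.

\begin{lemma}\label{lem:size}
If $1\le m\le1/q$, then $\log\varphi_\theta^\pm=O\big((m+K)\Lambda\big)$. If $1/q\le m\le3\Lambda/q$, then $\int_1^m1/\ell=O(\Lambda)$ and
\[
\log\varphi^\pm_\theta=2\Psi\mp2K\int_1^m\frac1\ell+O\big((1+N(m))\Lambda^2\big).
\]
\end{lemma}

All our estimates on droplets will follow from the next statement, which is proved in Appendix~\ref{app:adiab}. It places no restriction on the shape of the rectangle.

\begin{proposition}\label{prop:adiab}
Let $a,b\ge1$ be integers with $K\le m\le3\Lambda/q$.
\begin{enumerate}
\item[(i)] We have $D\varphi_1^+(a,b)\ge p^4\varphi_1^+(a,b)$.
\item[(ii)] Let $\psi=\varphi_1^--\exp(-\frac14\Lambda^{5/4})\,\varphi^-_{1/2}$. If $N(m)\ge K^4$, then $D\psi(a,b)\le0$.
\end{enumerate}
\end{proposition}

\section{Special case: growth of a single droplet}\label{sec:one}

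The result of this section does not use Theorem~\ref{thm:loc}. Let $m_1=\lceil\Lambda/q\rceil$.

\begin{theorem}\label{thm:one}
For both models,
\[
\exp\big(-2\Psi-O(\Lambda^{14})\big)\le\Pi(\infty)\le\Pi(m_1)\le\exp\big(-2\Psi+O(\Lambda^4)\big).
\]
\end{theorem}

\begin{proof}
We will use that at most $p^{-5}$ rectangles of size at most $3\Lambda/q$ contain the origin.

\smallskip\noindent\emph{Upper bound.}
Apply \eqref{eq:inverse} to $R=\{0\}$ and $\varphi=\varphi_1^+\mathbf 1_{\{K\le m\le2m_1\}}$, so that the left-hand side is zero. Let $\varphi_*$ be the minimum of $\varphi_1^+$ over rectangles of size $m_1$ or $m_1+\frac12$. Since $N\le1$ on $[m_1,\infty)$, Lemma~\ref{lem:size} gives $\log\varphi_*=2\Psi+O(\Lambda^4)$. We split the sum according to the size $m$ of $R'$.

The terms with $m<K$ have total absolute value at most $\e^{O(\Lambda^4)}$, by Lemma~\ref{lem:size}.

The terms with $K\le m\le2m_1-4$ are non-negative, by Proposition~\ref{prop:adiab}(i). If $\Delta(0)$ has size at least $m_1$, then absorption passes through a rectangle of size $m_1$ or $m_1+\frac12$. The sum of $G(\{0\},R')$ over such rectangles is therefore at least $\Pi(m_1)$, and these terms contribute at least $p^4\varphi_*\Pi(m_1)$.

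For $m>2m_1-4$ we have $G(\{0\},R')\le\Pi(m_1)$. Moreover $2K\int_{m_1+1/2}^{m}1/\ell\ge K\Lambda=\Lambda^4$, because $1/\ell\ge q$. Lemma~\ref{lem:size} then gives $|D\varphi(R')|\le\varphi_*\exp(-\Lambda^4+O(\Lambda^2))$, and $D\varphi(R')$ vanishes for $m>2m_1$.

Altogether,
\[
0\ge\big(p^4-p^{-5}\e^{-\Lambda^4+O(\Lambda^2)}\big)\varphi_*\Pi(m_1)-\e^{O(\Lambda^4)},
\]
which is the upper bound.

\smallskip\noindent\emph{Lower bound.}
The function $N$ is unimodal, so $\{N\ge K^4\}$ is an interval. It contains $n_0=\lceil2K^4\rceil$, and its right endpoint $m_2$ lies in $[1/q+4,\Lambda/q]$. Apply \eqref{eq:inverse} to $R_0=[0,n_0)^2$ and $\varphi=\psi\,\mathbf 1_{\{m\le m_2\}}$.

Since $\delta=0$ for $R_0$, the left-hand side is at least $\frac12\varphi_1^-(R_0)\ge\e^{-O(\Lambda^{13})}$. On the right-hand side, the terms with $m\le m_2-4$ are non-positive by Proposition~\ref{prop:adiab}(ii), and those with $m>m_2$ vanish. For the remaining ones $N\asymp K^4=\Lambda^{12}$, so $|D\varphi|\le\exp(2\Psi+O(\Lambda^{14}))$. Hence there is a rectangle $R\supset R_0$ of size greater than $m_2-4$ with
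\begin{equation}\label{eq:goodR}
G(R_0,R)\ge\exp\big(-2\Psi-O(\Lambda^{14})\big).
\end{equation}

Let $n=\lceil m_2\rceil-4$, so that $\e^{-\nu qn}\asymp qK^4$. The rectangle $R$ contains a segment of $n$ sites, which is $[0,n)\times\{0\}$ in suitable coordinates. In these coordinates, let $\mathcal F$ be the event that $A$ meets each of the sets
\[
[0,n)\times[j,j+\nu)\quad(1\le j<n),\qquad [0,j)\times[j,j+\nu)\ \text{ and }\ [j,j+\nu)\times[0,j)\quad(j\ge n).
\]
On $\mathcal F$, a rectangle that is closed in $\Z^2$ and contains $R$ contains every square $[0,j)^2$, by induction. By the Harris inequality \cite{Har} (increasing events are positively correlated),
\[
\pp(\mathcal F)\ge(1-\e^{-\nu qn})^n\prod_{j\ge n}(1-\e^{-\nu qj})^2\ge\exp\big(-O(\Lambda K^4)\big).
\]
The event that $A$ contains the bottom row and left column of $R_0$ has probability at least $p^{2n_0}=\e^{-O(\Lambda^{13})}$, and it forces $\Delta(0)\supset R_0$. If also $\Delta_R(R_0)=R$ and $\mathcal F$ occur, then $\Delta(0)$ is unbounded. All three events are increasing, so the Harris inequality and \eqref{eq:goodR} complete the proof.
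\end{proof}

\section{General case: infection time and critical probability}\label{sec:gen}

The passage from one droplet to the whole lattice follows the usual lines \cite{AL,Hol}. A rectangle $R$ is \emph{internally filled} if $A\cap R$ eventually infects all of $R$. Let $L=\lceil p^{-3}\rceil$, and call \emph{seed} an internally filled rectangle whose longer side has length in $[L,2L]$.

\begin{lemma}\label{lem:invade}
Let $B$ be an $n\times n$ square with $L\le n\le\exp(p^{-3/2})$. With probability $1-o(1)$, the following hold.
\begin{enumerate}
\item[(i)] If $B$ contains a seed, then $A\cap B$ infects all of $B$ by time $6nL$.
\item[(ii)] If $\log n\ge\Psi+\Lambda^{15}$, then $B$ contains a seed.
\end{enumerate}
\end{lemma}

\begin{proof}
Except with probability at most $2n^2(1-p)^L=o(1)$, every horizontal or vertical segment of $L$ sites in $B$ meets $A$. An infected segment of this kind then infects each adjacent parallel one within $L$ steps, under either rule. A seed is infected within $4L^2$ steps. It produces a strip of width $L$ across $B$ within $nL$ further steps, and this strip infects $B$ within $nL$ more. This proves (i).

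The square $B$ contains $\lfloor n/5L\rfloor^2$ disjoint squares of side $5L$. Each contains a seed if a given central site $x$ lies in $A$ and $\Delta(x)$ is unbounded: stop the absorption when the longer side first reaches $L$. These squares thus contain seeds independently, each with probability at least $p\,\Pi(\infty)$. By Theorem~\ref{thm:one}, $\lfloor n/5L\rfloor^2p\,\Pi(\infty)\to\infty$, which proves (ii).
\end{proof}

We can now prove our main result.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for the two-neighbour model with the constants \eqref{eq:values2} and $\lambda_1=\pi^2/18$, and for the Frob\"ose model with the constants \eqref{eq:values1},
\[
\lim_{p\to0}\pp\Big(\Big|\log\tau-\frac{\lambda_1}p+\frac{\lambda_2}{p^{1/2}}-\frac{\lambda_3}{p^{1/4}}\Big|\le\log^C(1/p)\Big)=1 .
\]
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:invade} to a square of side $\lceil\exp(\Psi+\Lambda^{15})\rceil$ containing the origin. It gives $\log\tau\le\Psi+2\Lambda^{15}$ with probability $1-o(1)$.

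For the lower bound, we first check by induction on time that the local dynamics started from $x$ creates no germ and no new infection outside $\Delta(x)$. As long as this holds, $\partial\Delta(x)$ contains no infected site. A site outside $\Delta(x)$ and adjacent to it is then healthy. If $\nu=2$, three of its neighbours lie in $\partial\Delta(x)$. If $\nu=1$, any unit square containing it and meeting $\Delta(x)$ has a second corner in $\partial\Delta(x)$. In both cases it stays healthy.

Germs spread at speed at most one. Hence $\tloc\le n$ implies that $0\in\Delta(x)$ for some $x\in A$ with $|x|_1\le n$, and then $\Delta(x)$ has size at least $1+|x|_1/2$. We take a union bound over $x$. The sites with $|x|_1\le8$ contribute $O(p)$. If $8<|x|_1\le2m_1$, at least four absorptions are needed, so five sites of $A$ lie within distance $8$ of $x$. These sites $x$ contribute $O(p^5m_1^2)=o(1)$. The remaining sites contribute $O(n^2\Pi(m_1))$, which is $o(1)$ for $n=\exp(\Psi-\Lambda^5)$ by Theorem~\ref{thm:one}. Thus $\log\tloc\ge\Psi-\Lambda^5$ with probability $1-o(1)$, and Theorem~\ref{thm:loc} concludes the proof.
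\end{proof}

For the two-neighbour model, let $p_c(n)$ be the value of $p$ at which the $n\times n$ square is internally filled with probability $\frac12$.

\begin{corollary}\label{cor:pc}
With $\lambda_1=\pi^2/18$ and $\lambda_2,\lambda_3$ as in \eqref{eq:values2},
\[
p_c(n)=\frac{\lambda_1}{\log n}-\frac{\lambda_2\lambda_1^{1/2}}{(\log n)^{3/2}}+\frac{\lambda_3\lambda_1^{3/4}}{(\log n)^{7/4}}+O\Big(\frac{(\log\log n)^C}{(\log n)^2}\Big).
\]
\end{corollary}

\begin{proof}
Take $p=p_c(n)$ with $n$ large. By \cite{Hol}, $p\log n\to\lambda_1$, so Lemma~\ref{lem:invade} applies to an $n\times n$ square containing the origin. Since this square is internally filled with probability $\frac12$, the lemma forces $\log n<\Psi+\Lambda^{15}$.

Conversely, the Aizenman--Lebowitz lemma \cite{AL} states that, for every $L\le n$, an internally filled $n\times n$ square contains an internally filled rectangle with longer side in $[L,2L]$. By Lemma~\ref{lem:invade}(i), $\pp(\tau\le6nL)\ge\frac12-o(1)$. Theorem~\ref{thm:main} then gives $\log(6nL)\ge\Psi-\Lambda^C$. Taking $C\geq15$, we obtain
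\[
p\log n=\lambda_1-\lambda_2p^{1/2}+\lambda_3p^{3/4}+O(p\Lambda^C).
\]
In particular $p=(\lambda_1/\log n)\big(1+O((\log n)^{-1/2})\big)$. Inserting this in the right-hand side gives the result.
\end{proof}

\begin{remarks}\label{rem:HT}\hfill
\begin{itemize}
\item Theorem~1.3 of \cite{HT} states a two-term expansion for the two-neighbour model with $\lambda_2\approx7.0545$. To the printed accuracy, this is twice the value in \eqref{eq:values2}. The two statements are incompatible, and Theorem~\ref{thm:main} corrects that value. The only result of \cite{HT} that we use is Theorem~\ref{thm:loc}, which is proved there independently of the second-order asymptotics.
\item The normalization of $h$ admits a simple heuristic check. A long side of length $b$ is stopped with probability $\e^{-\nu qb}$, so a large two-neighbour droplet should behave like a Frob\"ose droplet with $q$ replaced by $2q$. The Frob\"ose function $h(z)=\sqrt{\mu/(\e^z-1)}$, on which we agree with \cite{HT}, then predicts $h(z)\sim\sqrt{2\mu}\,\e^{-z}$ as $z\to\infty$ for $\nu=2$. This is what Appendix~\ref{app:data} gives.
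\end{itemize}
\end{remarks}

\begin{example}
Figure~1 of \cite{HT} reports a deterministic numerical estimate of $p\log\tau$ for the local Frob\"ose model. Dividing by $p$ and subtracting the first two, or all three, terms of $\Psi$ leaves the following remainders.
\[
\begin{array}{c|ccccc}
p&2^{-9}&2^{-11}&2^{-13}&2^{-15}&2^{-17}\\\hline
\text{two terms}&18.63&24.24&31.46&40.94&53.59\\
\text{three terms}&9.46&11.26&13.11&14.99&16.89
\end{array}
\]
No parameter has been fitted, and the last row is nearly linear in $\log(1/p)$.
\end{example}

\appendix

\section{Instantaneous spectral data}\label{app:data}

We parametrize $z\in(0,\infty)$ by $y\in(0,1)$, taking $y=f$ if $\nu=1$ and $y=f\e^{g}$ if $\nu=2$. Write $\Upsilon=1-y+y^2$. Solving $k(z,g)=0$ and differentiating gives:
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c}
&\nu=1&\nu=2\\\hline
f,\ \ \e^{-z}&y,\ \ 1-y&y^2/\Upsilon,\ \ (1-y)/\Upsilon\\
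\mathrm dz/\mathrm dy&1/(1-y)&y(2-y)/\big((1-y)\Upsilon\big)\\
\e^{g}&1/y&\Upsilon/y\\
k(z,g-\xi)&1-\e^{-\xi}&1-y\e^{-\xi}-(1-y)\e^{-2\xi}\\
\kappa&1&2-y\\
w_*&0&(1-y)^2/\big(y(2-y)\big)\\
-g'&(1-y)/y&(1-y)^2(1+y)/\big(y^2(2-y)\big)\\
g''&(1-y)/y^2&(1-y)^2(4-y+y^2)\Upsilon/\big(y^4(2-y)^3\big)\\
h^2/\mu&(1-y)/y&(1-y)^2(3-y)/\big(y^2(2-y)^2\big)
\end{array}
\]
Changing variables in \eqref{eq:lambdas} yields \eqref{eq:values2} and \eqref{eq:values1}.

\begin{lemma}\label{lem:orders}
Uniformly in $m>0$,
\[
-\gamma'\asymp\chi^2\asymp\frac N{\ell^2},\qquad \gamma''\asymp\frac N{\ell^3},\qquad \omega\asymp\frac{N^{3/4}}{\ell^2},\qquad \e^{\nu\gamma}\asymp\frac1{p\ell}.
\]
Let $F$ be one of $1/\ell$, $-\gamma'$, $\gamma''$, $\chi$, $\omega$, $\omega/\chi$ or, if $\nu=2$, $w_*(q\,\cdot)$. Then $F^{(n)}=O(F\ell^{-n})$ for $n\le5$, and $F(m')\asymp F(m)$ whenever $|m'-m|\le\ell(m)/2$.
\end{lemma}

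\begin{proof}
The table gives $-g'\asymp h^2\asymp\e^{-\nu z}/f$, $g''\asymp\e^{-\nu z}/f^2$ and $\e^{\nu g}\asymp1/f$. At $z=qm$ we have $f=q\ell$ and $\e^{-\nu z}=N/\ell$, which gives the first claim.

Each $F$ is a product of powers of $q$, $y$ and $1-y$ with a fixed smooth positive function of $y\in[0,1]$. Moreover $\ell\,\partial_m=\kappa^{-1}y(1-y)\,\partial_y$, and $\ell'=\e^{-z}$ is smooth in $y\in[0,1]$. By induction, $\ell^nF^{(n)}/F$ is a fixed smooth function of $y\in[0,1]$, and hence bounded. The last claim follows by integrating $F'/F$, since $\ell$ is $1$-Lipschitz.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:size}]
We have $m/\ell\le1+qm$ and $|\delta|\le m$. Hence $\int_1^m1/\ell\le\log m+qm=O(\Lambda)$ and
\[
(\gamma'+\theta\omega)\delta^2=O\big((1+N)(1+qm)^2\big).
\]
On $(0,1/q]$ we have $\gamma\lesssim1+\log(1/qm)$, $\chi\lesssim m^{-1/2}$ and $\omega/\chi\lesssim m^{-3/4}$. Thus $\Phi(m)=O(m\Lambda)$ for $1\le m\le1/q$. On $[1/q,\infty)$ we have $N\asymp\e^{-\nu qm}/q$, and the integrand of $\Phi$ is $O\big(q(N+N^{1/4})\big)$. Thus $\Phi(m)=\Phi(\infty)+O(1+N(m))$ there. Finally,
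\[
\tfrac12\Phi(\infty)=\lambda_1q^{-1}-\lambda_2q^{-1/2}+\lambda_3q^{-1/4}=\Psi+O(1).\qedhere
\]
\end{proof}

\section{Proof of the adiabatic result}\label{app:adiab}

Fix integers $a,b\ge1$ with $K\le m\le3\Lambda/q$, and one of the functions $\varphi=\varphi_\theta^\pm$. For the lower sign we assume $N\ge K^4$. We regard $S=\log\varphi$ as a smooth function of real variables, and denote its partial derivatives by subscripts. Note that $\partial_a=\frac12(\partial_m+\partial_\delta)$ and $\partial_b=\frac12(\partial_m-\partial_\delta)$. Functions are evaluated at $(a,b)$ or at $m$ unless stated otherwise, and Lemma~\ref{lem:orders} is used freely. Set
\[
x=\frac{|\delta|}\ell,\qquad V=\gamma''\delta^2,\qquad \varrho=\chi+V+\frac K\ell,\qquad M=\varrho\ell,\qquad r=\frac{\sqrt{N+M}}{\ell}.
\]
We have $K/2\le\ell\le1/p$, $N\le\ell$ and $x\le1+qm\lesssim\Lambda$. Also $V\asymp Nx^2/\ell\le\e^{-qm}(1+qm)^2\lesssim1$. Consequently
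\begin{equation}\label{eq:scales}
M\asymp\sqrt N+Nx^2+K,\qquad Kp\le\varrho\lesssim1,\qquad \chi+\frac1\ell\lesssim r\lesssim\chi+\frac{\varrho}{\sqrt K}\lesssim\varrho .
\end{equation}

\subsection{Expansion around the instantaneous deformation}

Near $(a,b)$, the function $\varphi$ corresponds to the deformation $(s,t)=(S_a,S_b)$. Its distances to the zeros of $k_1$ and $k_2$ are $\xi=\gamma(b)-S_a$ and $\eta=\gamma(a)-S_b$. Differentiating \eqref{eq:test} gives
\begin{equation}\label{eq:xi}
\xi=\chi+\frac V2+I+\theta\omega\delta\pm\frac K\ell-\frac{\omega}{4\chi}+\frac{\theta\omega'\delta^2}2,\qquad I=\gamma(m-\delta)-\gamma(m)+\gamma'(m)\delta .
\end{equation}
The same formula with $-\delta$ in place of $\delta$ gives $\eta$.

\begin{lemma}\label{lem:tilt}
We have $\xi,\eta\gtrsim\varrho$ and $S_a,S_b=\gamma+O(1)$.
\end{lemma}

\begin{proof}
By \eqref{eq:scales}, $M\gtrsim N^{1/4}K^{1/2}$ and $M\gtrsim(Nx^2)^{3/4}K^{1/4}$. Therefore
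\[
\frac\omega\chi\asymp\frac{N^{1/4}}\ell=o(\varrho),\qquad |\omega'|\delta^2\lesssim\frac{N^{3/4}x^2}{\ell}\lesssim\varrho\,x^{1/2}K^{-1/4}=o(\varrho).
\]
For the lower sign, $K/\ell=o(\chi)$. By convexity, $I\ge0$.

It remains to control $\omega|\delta|=\sqrt{2\chi V}$. If $x>\frac12$, then $\omega|\delta|\lesssim N^{3/4}x^2/\ell=o(\varrho)$. If $x\le\frac12$, then $I\ge c_1V$ for an absolute $c_1>0$, so
\[
\omega|\delta|\le(1+2c_1)^{-1/2}\big(\chi+V/2+I\big).
\]
In both cases \eqref{eq:xi} gives $\xi\gtrsim\varrho$, and likewise $\eta\gtrsim\varrho$. Finally, $S_a=\gamma-\gamma'\delta+O(\varrho)$ and $S_b=\gamma+\gamma'\delta+O(\varrho)$, where $|\gamma'\delta|\lesssim Nx/\ell\lesssim1$.
\end{proof}

For $F(s,t)=\sum_{0\le i,j\le4}F_{ij}\e^{is+jt}$, let $\|F\|=\sum|F_{ij}|\e^{iS_a+jS_b}$. This norm is submultiplicative. Up to a constant, it bounds all derivatives of $F$ of order at most four within distance $O(1)$ of $(S_a,S_b)$.

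The table in Appendix~\ref{app:data} and $\xi>0$ give $\|k_1\|\le2$. If $\nu=2$, they also give $\|w_1\|\le2\e^{-qb+S_a}\lesssim\e^{-qb}(p\ell)^{-1/2}$. The same bounds hold for $k_2$ and $w_2$, with $a$ and $b$ exchanged. Hence, for both models,
\begin{equation}\label{eq:norms}
\|k_i\|\le2,\qquad \|W\|\lesssim\frac N{\ell^2}\asymp\chi^2,\qquad\|pw_i\|\lesssim\frac1\ell,\qquad\|\D\|\lesssim1,
\end{equation}
where $\D=\D_{a,b}$. From now on, functions of $(s,t)$ and their derivatives are evaluated at $(S_a,S_b)$.

\begin{lemma}\label{lem:taylor}
Let $Q(i,j)=S(a+i,b+j)-S-iS_a-jS_b$. On $[0,4]^2$ we have
\begin{equation}\label{eq:Q}
|\partial^\alpha Q|\lesssim r^2\ell^{2-|\alpha|}\quad(2\le|\alpha|\le5),\qquad|\partial^\alpha\e^Q|\lesssim r^{|\alpha|}\quad(|\alpha|\le5).
\end{equation}
Moreover $|D\varphi|\lesssim\varphi$, and
\begin{equation}\label{eq:taylor}
\frac{D\varphi}\varphi=\sum_{|\alpha|\le4}\frac{(\partial^\alpha\e^Q)(0)}{\alpha!}\,\partial^\alpha\D+O(r^5).
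\end{equation}
\end{lemma}

\begin{proof}
For $2\le|\alpha|\le5$, differentiating \eqref{eq:test} gives, on $[a,a+4]\times[b,b+4]$,
\[
\ell^{|\alpha|}|\partial^\alpha S|\lesssim(1+N)(1+x^2)+K\lesssim N+M,
\]
because $x^2\lesssim K$. This is the first bound in \eqref{eq:Q}. Since $Q$ and its gradient vanish at $0$, both are $O(r^2)$. The second bound follows, as $1/\ell\lesssim r\lesssim1$. Now
\[
\frac{D\varphi}\varphi=\sum_{i,j}d_{ij}\,\e^{iS_a+jS_b}\,\e^{Q(i,j)}.
\]
This is $O(1)$ since $\|\D\|\lesssim1$. Expanding $\e^Q$ to fourth order at $0$ gives \eqref{eq:taylor}.
\end{proof}

\subsection{Two regimes}

When $\varrho$ is much larger than $\chi$, the first term of \eqref{eq:symbol} dominates.

\begin{lemma}\label{lem:crude}
There is an absolute $\varepsilon\in(0,\frac12)$ such that $\chi\le\varepsilon\varrho$ implies $D\varphi\ge p^4\varphi$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:tilt}, $k_1\ge1-\e^{-\xi}\gtrsim\varrho$, and likewise $k_2\gtrsim\varrho$. For $|\alpha|\le4$, \eqref{eq:norms} and $\varrho\lesssim1$ then give
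\[
|\partial^\alpha k_i|+|\partial^\alpha(pw_i)|\lesssim\varrho^{-|\alpha|}k_i,\qquad|\partial^\alpha W|\lesssim(\chi/\varrho)^2\varrho^{-|\alpha|}k_1k_2 .
\]
By \eqref{eq:symbol} and the Leibniz rule,
\[
\D=k_1^2k_2^2\big(1+O(\chi^2/\varrho^2)\big),\qquad|\partial^\alpha\D|\lesssim\varrho^{-|\alpha|}k_1^2k_2^2 .
\]
Also $r^5\lesssim(r/\varrho)\,k_1^2k_2^2$. Thus \eqref{eq:taylor} and \eqref{eq:scales} yield
\[
\frac{D\varphi}\varphi=k_1^2k_2^2\Big(1+O\big(\chi/\varrho+K^{-1/2}\big)\Big).
\]
For $\varepsilon$ small enough, this is $\gtrsim\varrho^4\ge K^4p^4$.
\end{proof}

In the complementary regime we need the exact cancellations. Introduce
\[
\iota=N^{-1/4},\qquad v=\frac V\chi,\qquad\sigma=\pm\frac K{\ell\chi},\qquad\varpi=\frac\omega{\chi^2}.
\]
In either regime these quantities satisfy
\begin{equation}\label{eq:dimless}
|\sigma|\asymp K\iota^2,\qquad\varpi\asymp\iota,\qquad x^2\asymp v\iota^2,\qquad\frac1\ell\asymp\iota^2\chi,\qquad\chi\lesssim\iota^2,\qquad v=\tfrac12\varpi\,\omega\delta^2 .
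\end{equation}

\begin{lemma}\label{lem:fine}
Assume $\chi>\varepsilon\varrho$. Put $\kappa_1=\kappa(qb)$, $\kappa_2=\kappa(qa)$, $d=2\sqrt2-2$ and
\[
U=2(1-\theta^2)v+2\sigma+(v+\sigma)^2,\qquad\Err=\iota\,(v+|\sigma|+\iota).
\]
Then
\begin{equation}\label{eq:fine}
\frac{D\varphi}{\varphi}=\kappa_1^2\kappa_2^2\,\chi^4\Big(U(d+U)-\frac d2(1-\theta)\varpi+O(\Err)\Big).
\end{equation}
\end{lemma}

\begin{proof}
The assumption gives $v,|\sigma|\lesssim1$ and $M\asymp\sqrt N$. Hence $x\lesssim\iota\lesssim K^{-1/2}$, $r\asymp\chi$ and $p\le1/\ell\lesssim\iota^2$. Since $I=V/2+O(Vx)$ and $\omega'\delta^2=O(V\iota)$, formula \eqref{eq:xi} becomes
\begin{equation}\label{eq:xieta}
\frac\xi\chi=1+v+\sigma-\frac\varpi4+\frac{\theta\omega\delta}\chi+O(v\iota),\qquad
\frac\eta\chi=1+v+\sigma-\frac\varpi4-\frac{\theta\omega\delta}\chi+O(v\iota),
\end{equation}
where $(\omega\delta/\chi)^2=2v$. In particular $\xi,\eta\lesssim\chi$.

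\smallskip\noindent\emph{Reduction to a polynomial.}
Let $X=\gamma(b)-s$, $Y=\gamma(a)-t$ and $W_0=p\,w_*(qa)w_*(qb)$. At $X=Y=0$, the function $W$ equals $\kappa_1\kappa_2W_0$. By Taylor's formula and \eqref{eq:norms}, for $|\alpha|\le4$,
\begin{gather*}
|\partial^\alpha(k_1-\kappa_1X)|+|\partial^\alpha(k_2-\kappa_2Y)|\lesssim\chi^{2-|\alpha|},\\
|\partial^\alpha(W-\kappa_1\kappa_2W_0)|\lesssim\chi^{3-|\alpha|},\qquad|\partial^\alpha(pw_i)|\lesssim\iota^2\chi^{1-|\alpha|}.
\end{gather*}
Since $W_0\lesssim\chi^2$ and $\chi,p\lesssim\iota^2$, we obtain from \eqref{eq:symbol}
\[
\partial^\alpha\D=\kappa_1^2\kappa_2^2\,\partial^\alpha\big(X^2Y^2-4W_0XY+2W_0^2\big)+O(\iota^2\chi^{4-|\alpha|}).
\]
By \eqref{eq:Q}, replacing $Q$ by its quadratic part $\frac12S_{aa}i^2+S_{ab}ij+\frac12S_{bb}j^2$ changes $(\partial^\alpha\e^Q)(0)$ by $O(\iota^2\chi^{|\alpha|})$. Also $r^5\lesssim\iota^2\chi^4$. So \eqref{eq:taylor} gives $D\varphi/\varphi=\kappa_1^2\kappa_2^2\big(P+O(\iota^2\chi^4)\big)$, with
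\[
P=\xi^2\eta^2+4S_{ab}\xi\eta+2S_{ab}^2+S_{bb}\xi^2+S_{aa}\eta^2+S_{aa}S_{bb}-4W_0(\xi\eta+S_{ab})+2W_0^2 .
\]
Set $c=W_0-S_{ab}$. As $\mu+\bar\mu=4$ and $\mu\bar\mu=2$,
\begin{equation}\label{eq:P}
P=(\xi\eta-\mu c)(\xi\eta-\bar\mu c)+S_{bb}\xi^2+S_{aa}\eta^2+S_{aa}S_{bb}.
\end{equation}

\smallskip\noindent\emph{Evaluation of the polynomial.}
From \eqref{eq:test},
\[
S_{mm}=2\gamma'+O(M/\ell^2)=2\gamma'+O(\iota^2\chi^2),\qquad S_{\delta\delta}=-2\gamma'-2\theta\omega,\qquad S_{m\delta}=O(\chi^2\iota\sqrt v).
\]
Up to errors $O(\iota^2\chi^2)$, we therefore have
\[
S_{ab}=\gamma'+\tfrac12\theta\omega,\qquad S_{aa}=\tfrac12(-\theta\omega+S_{m\delta}),\qquad S_{bb}=\tfrac12(-\theta\omega-S_{m\delta}).
\]
The terms linear in $\delta$ cancel in $W_0$, so $W_0=q\,w_*(qm)^2\big(1+O(x^2+p)\big)$. By definition, $\chi^2=\mu\big(q\,w_*(qm)^2-\gamma'\big)$. Hence
\[
\mu c/\chi^2=1-\tfrac12\mu\theta\varpi+O(\iota^2).
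\]
From \eqref{eq:xieta},
\[
\frac{\xi\eta}{\chi^2}=1+U-\frac\varpi2+O(\Err),\qquad\frac{\xi^2+\eta^2}{2\chi^2}=1+O(v+|\sigma|+\iota),\qquad\frac{\xi^2-\eta^2}{\chi^2}=O(\sqrt v).
\]
The last three terms of \eqref{eq:P} thus add up to
\[
-\tfrac12\theta\omega(\xi^2+\eta^2)+\tfrac12S_{m\delta}(\eta^2-\xi^2)+O(\iota^2\chi^4)=\chi^4\big(-\theta\varpi+O(\Err)\big).
\]
Since $1-\bar\mu/\mu=d$ and $U=O(v+|\sigma|)$, the first term of \eqref{eq:P} is $\chi^4$ times
\[
\Big(U+\frac{\mu\theta-1}2\varpi+O(\Err)\Big)\big(d+U+O(\iota)\big)=U(d+U)+\frac d2(\mu\theta-1)\varpi+O(\Err).
\]
Finally, $d\mu/2-1=\sqrt2-1=d/2$. The total coefficient of $\varpi$ is therefore $-\frac d2(1-\theta)$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition~\ref{prop:adiab}]
Recall that $\kappa_1,\kappa_2\in[1,2]$. Whenever $\chi>\varepsilon\varrho$, we have $\chi^4|\sigma|=\chi^3K/\ell\gtrsim K^4p^4$.

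(i) By Lemma~\ref{lem:crude}, we may assume $\chi>\varepsilon\varrho$. Here $\theta=1$ and $\sigma>0$, so $U\ge\sigma+v^2$. Since $\iota\asymp\sqrt{\sigma/K}$ and $\sigma\lesssim1$, we have $\Err=o(\sigma+v^2)$. By \eqref{eq:fine}, $D\varphi/\varphi\gtrsim\chi^4\sigma$, which proves the claim.

(ii) Now $\iota\le1/K$, $\sigma<0$ and $|\sigma|\lesssim\iota$. Put $H=\omega\delta^2$, so that $v\asymp\iota H$ by \eqref{eq:dimless}. We claim that
\begin{equation}\label{eq:twosigns}
D\varphi_1^-\le-p^4\varphi_1^-\quad\text{if }H\le\Lambda^{5/4},\qquad\qquad D\varphi_{1/2}^-\ge p^4\varphi_{1/2}^-\quad\text{if }H\ge\Lambda .
\end{equation}
In the first case, $v$ and $\sigma$ are $o(1)$, so $\varrho\le2\chi$ and Lemma~\ref{lem:fine} applies. Both $v^2$ and $\Err$ are $O(\iota^2\Lambda^{5/2})=o(|\sigma|)$. The bracket in \eqref{eq:fine} is therefore $(2d+o(1))\sigma$, as required. In the second case, we may again assume $\chi>\varepsilon\varrho$. Now $\sigma$, $\varpi$ and $\Err$ are all $o(v)$, and $U\ge\frac32v+2\sigma\ge v$. The bracket is at least $dv/2\ge|\sigma|$. This proves \eqref{eq:twosigns}.

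We combine \eqref{eq:twosigns} with the identity $\varphi^-_{1/2}=\e^{H/2}\varphi_1^-$ and the bound $|D\varphi|\lesssim\varphi$ of Lemma~\ref{lem:taylor}. If $H\le\Lambda$, then
\[
D\psi/\varphi_1^-\le-p^4+O\big(\e^{\Lambda/2-\Lambda^{5/4}/4}\big)<0 .
\]
If $\Lambda\le H\le\Lambda^{5/4}$, both terms of $D\psi$ are negative. If $H\ge\Lambda^{5/4}$, then
\[
D\psi/\varphi_1^-\le O(1)-p^4\e^{\Lambda^{5/4}/4}<0 .\qedhere
\]
\end{proof}

\begin{thebibliography}{HJPR18}
\bibitem[AL88]{AL} M.~Aizenman and J.~L.~Lebowitz, \emph{Metastability effects in bootstrap percolation}, J. Phys. A \textbf{21} (1988), 3801--3813.
\bibitem[CLR79]{CLR} J.~Chalupa, P.~L.~Leath and G.~R.~Reich, \emph{Bootstrap percolation on a Bethe lattice}, J. Phys. C \textbf{12} (1979), L31--L35.
\bibitem[EFW21]{EFW} A.~Elvey Price, W.~Fang and M.~Wallner, \emph{Compacted binary trees admit a stretched exponential}, J. Combin. Theory Ser. A \textbf{177} (2021), 105306.
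\bibitem[Fro89]{Fro} K.~Frob\"ose, \emph{Finite-size effects in a cellular automaton for diffusion}, J. Stat. Phys. \textbf{55} (1989), 1285--1292.
\bibitem[GH08]{GH08} J.~Gravner and A.~E.~Holroyd, \emph{Slow convergence in bootstrap percolation}, Ann. Appl. Probab. \textbf{18} (2008), 909--928.
\bibitem[GH09]{GH09} J.~Gravner and A.~E.~Holroyd, \emph{Local bootstrap percolation}, Electron. J. Probab. \textbf{14} (2009), 385--399.
\bibitem[GHM12]{GHM} J.~Gravner, A.~E.~Holroyd and R.~Morris, \emph{A sharper threshold for bootstrap percolation in two dimensions}, Probab. Theory Related Fields \textbf{153} (2012), 1--23.
\bibitem[Har60]{Har} T.~E.~Harris, \emph{A lower bound for the critical probability in a certain percolation process}, Proc. Cambridge Philos. Soc. \textbf{56} (1960), 13--20.
\bibitem[HJPR17]{HJPR} E.~P.~Hanson, A.~Joye, Y.~Pautrat and R.~Raqu\'epas, \emph{Landauer's principle for trajectories of repeated interaction systems}, arXiv:1705.08281 (2017).
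\bibitem[HM19]{HM} I.~Hartarsky and R.~Morris, \emph{The second term for two-neighbour bootstrap percolation in two dimensions}, Trans. Amer. Math. Soc. \textbf{372} (2019), 6465--6505.
\bibitem[Hol03]{Hol} A.~E.~Holroyd, \emph{Sharp metastability threshold for two-dimensional bootstrap percolation}, Probab. Theory Related Fields \textbf{125} (2003), 195--224.
\bibitem[HT24]{HT} I.~Hartarsky and A.~Teixeira, \emph{Bootstrap percolation is local}, arXiv:2404.07903 (2024).
\bibitem[KR19]{KR} D.~M.~Kane and R.~C.~Rhoades, \emph{A proof of Andrews' conjecture on partitions with no short sequences}, Forum Math. Sigma \textbf{7} (2019), e17.
\end{thebibliography}

\end{document}
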